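\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\hE}{\widehat{\mathcal{E}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Ext}{\mathcal{E}xt}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fuchs}{\operatorname{Fuchs}}
\newcommand{\HR}{\operatorname{HolReg}}
\newcommand{\mP}{\mu\!\operatorname{Perv}}
\title{\textbf{An algebraic Riemann--Hilbert correspondence\\ for microlocal perverse sheaves}}
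\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that on any smooth complex algebraic contact variety, microlocal perverse sheaves with algebraic support are equivalent to holonomic systems of formal microdifferential equations which have algebraic coefficients and are regular everywhere, infinity included. The support may be non-compact and arbitrarily singular. This refines the analytic correspondence of Waschkies and of C\^ot\'e--Kuo--Nadler--Shende in the way that Deligne's existence theorem refines the correspondence between local systems and holomorphic connections.
\end{abstract}

\tableofcontents

\section{Introduction}

Kashiwara \cite{K} attached a stack of microdifferential modules to every complex contact manifold and asked for a topological description of its regular holonomic objects. After Andronikof's work on germs \cite{An}, Waschkies \cite{W} gave such a description on the projective cotangent bundle $P^*X$: regular holonomic $\E_X$-modules are equivalent to microlocal perverse sheaves. C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS1,CKNS2} extended the definition and the equivalence to all complex contact manifolds.

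These theorems produce equations with holomorphic coefficients. The classical Riemann--Hilbert problem asks for more. On an algebraic variety the equation should be algebraic, and regularity at infinity should make it unique. For local systems this is Deligne's theorem \cite{D}, and for perverse sheaves it is the algebraic Riemann--Hilbert correspondence \cite{HTT}. The microlocal algebras of representation theory are usually algebraic too: their symbols are formal series of regular functions \cite{G,BPW}. In the projective case one can compare them with analytic ones by GAGA (cf.\ \cite{Ch}), but we know of no existence theorem for non-compact singular supports.

We prove such a theorem. A smooth algebraic contact variety $V$ carries a Zariski algebroid $\hE_V$ of formal microdifferential operators. A regular holonomic module with support $\Lambda$ determines an algebraic connection on a dense open subset of the cone over $\Lambda$. We call the module \emph{Fuchsian} if this connection is regular in Deligne's sense. Our main result, Theorem \ref{main}, is that for every closed Legendrian subvariety $\Lambda\subset V$ the microlocal Riemann--Hilbert correspondence lifts to an equivalence
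$$ \Fuchs_\Lambda(\hE_V)\;\simeq\;\mP_\Lambda(V^{\an}). $$
There is no properness assumption and no assumption on the singularities of $\Lambda$, and $V$ need not be locally isomorphic to a projective cotangent bundle. As in \cite{W,CKNS2}, the statement concerns abelian categories. We do not compare higher extension groups.

Deligne's method of extending to a compactification does not apply directly, because the contact structure need not extend. It does give an algebraic structure over the smooth part of $\Lambda$. The difficulty is to carry this structure across a non-compact singular locus. For coherent sheaves that is impossible in general: the subsheaf of $\OO_{\C^2}^2$ generated by $x\OO_{\C^2}^2$ and $(1,e^y)$ equals $\OO_{\C^2}^2$ outside $x=0$, but is not an algebraic subsheaf. We exclude such behaviour by turning the module, along the singular locus, into a regular connection in one more variable.

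The paper is arranged as follows.

\textbf{Section 2} constructs $\hE_V$, following Kashiwara, and defines Fuchsian systems. It also provides formal Darboux charts along isotropic subvarieties.

\textbf{Section 3} contains the local structure theorem: a regular system in generic position, given only formally along a submanifold, comes from a convergent regular connection. The idea of reading a microdifferential module in generic position as a $\mathcal D$-module is due to Kashiwara--Kawai \cite{KK} (see also \cite[Theorem 8.6.3]{Bj}), and we use the commutative reduction of Kashiwara--Vilonen \cite{KV}. In the formal setting the essential input is the regularity criterion of Andr\'e and Kedlaya. As an intermediate step we deduce that formal regular systems converge.

\textbf{Section 4} proves the algebraization theorem, first on the smooth locus, then in codimension one, and then everywhere.

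\textbf{Section 5} gives the correspondence and some consequences.

\textbf{Appendix A} states the results on regular connections that we use. They are quoted as (R1)--(R4).

\section{Algebraic microdifferential systems}

\subsection{Notations}

Let $V$ be a smooth complex algebraic contact variety of dimension $2n+1$ and let $\gamma:\wt V\to V$ be its symplectization. This is a $\C^\times$-bundle with a symplectic form of degree one. We write $\wt Z=\gamma^{-1}(Z)$ for $Z\subset V$, $\OO(j)$ for the sheaf on $V$ of homogeneous functions of degree $j$, and $H_h=\{h,\cdot\}$. Contraction with the Euler field shows that a closed homogeneous form of non-zero degree is exact.

To \emph{shrink} $V$ along a subvariety $Z$ means to replace $V$ by a Zariski open subset meeting every component of $Z$. A coherent sheaf with support of dimension at most $n$ is \emph{pure} if it has no non-zero section with support of smaller dimension.

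\subsection{The algebraic quantization}

\begin{defi}
A \emph{symbol algebra} on $V$ is the sheaf $\A=\bigcup_m\A(m)$, where $\A(m)=\prod_{j\le m}\OO(j)$, with an associative product $a\star b=\sum_{k\ge0}c_k(a,b)$ with unit $1$. Here $c_k$ is a bidifferential operator, homogeneous of degree $-k$, and
$$c_0(a,b)=ab,\qquad c_1(a,b)=\tfrac12\{a,b\},\qquad c_k(b,a)=(-1)^kc_k(a,b).$$
An \emph{isomorphism} of symbol algebras is an algebra isomorphism $1+\Phi_2+\Phi_4+\cdots$, where $\Phi_k$ is a differential operator, homogeneous of degree $-k$.
\end{defi}

The parity condition says that $a^*=(-1)^ja$, for $a\in\OO(j)$, is an anti-involution. If $X$ has \'etale coordinates, the ring $\hE_X$ of formal microdifferential operators on $P^*X$ is a symbol algebra by means of Weyl symbols, and $*$ is the formal adjoint. The next lemma is the algebraic form of the local statements underlying \cite{K}.

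\begin{lemma}\label{symbol}
Let $V$ be affine, with \'etale coordinates and with $\OO(1)$ trivial.
\begin{itemize}
\item[(i)] A symbol algebra exists, and any two are isomorphic.
\item[(ii)] Every automorphism is $\operatorname{Ad}(P)$ for a unique $P\in1+\A(-1)$ with $P^*P=1$.
\end{itemize}
The same holds on the formal completion of $V$ along a smooth closed subvariety, and locally on a complex contact manifold.
\end{lemma}

\begin{proof}
The coordinates give an invariant torsion-free connection on $\wt V$, and the usual correction makes it symplectic. Fedosov's universal formulas \cite{F} then give a symbol algebra.

Suppose that two products first differ in degree $-k$. The difference is a Hochschild cocycle. If $k$ is even, it is symmetric, hence the coboundary of some $\Phi_k$, and can be removed. If $k$ is odd, it is a bivector field. By the Jacobi identity the corresponding $2$-form is closed. Its degree is $2-k\neq0$, so it is exact, and the difference is removed by the exponential of a vector field of even degree $1-k$. This proves (i).

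The first term $\Phi_k$ of an automorphism is a symplectic vector field of degree $-k$. Hence $\Phi_k=H_h$ with $h\in\OO(1-k)$, and $h^*=-h$. Divide by $\operatorname{Ad}(\exp_\star h)$ and iterate. Uniqueness holds because the centre of $\A$ is $\C$.
\end{proof}

Choose symbol algebras on a covering of $V$ and isomorphisms on the overlaps. By (ii) they glue to an algebroid $\hE_V$ on the Zariski site. This is the gluing procedure of \cite{K}, so the analytification of $\hE_V$ is the formal completion $\hE_{V^\an}$ of Kashiwara's algebroid $\E_{V^\an}$.

Our arguments are local, so we fix $\A$ and an invertible element $\hbar$ of order $-1$. A \emph{lattice} of a coherent $\A$-module is a coherent $\A(0)$-submodule which generates it. For a lattice $L$ we put
$$L_k=L/\hbar^kL .$$
We use the standard properties of coherent modules over complete filtered algebras (cf.\ \cite[Chapter 1]{KS}). In particular $L=\varprojlim L_k$, and a complete module without $\hbar$-torsion is coherent if its reduction is.

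Since $\star$ is bidifferential, the algebras $\A(0)/\hbar^k\A(0)$ can be formed with coefficients in a localization, a completion or the analytification of $\OO_V$. These extensions of scalars are flat, and on the graded pieces they are the usual ones. We put $L^\an=\varprojlim L_k^\an$. Analytification of coherent $\A$-modules is exact and faithful.

\subsection{Formal Darboux charts}

Let $Z\subset V$ be smooth and isotropic, of dimension $n-m$, with \'etale coordinates $y$. Put $X=Z\times\C^m\times\C$, with coordinates $(y,x,t)$ and dual coordinates $(\eta,\xi,\tau)$. Embed $Z$ in $P^*X$ by $x=t=0$, $\eta=\xi=0$.

\begin{lemma}\label{chart}
After shrinking $V$ along $Z$, there is a contact isomorphism between the formal completions of $V$ and $P^*X$ along $Z$. Every such isomorphism lifts to an isomorphism of the completed symbol algebras.
\end{lemma}

\begin{proof}
After shrinking, there is an equivariant symplectic splitting
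$$T\wt V|_{\wt Z}\simeq T\wt Z\oplus T^*\wt Z\oplus (T\wt Z^\perp/T\wt Z)$$
with trivial last summand. By formal smoothness we can identify the two completions equivariantly so that the symplectic forms agree modulo the ideal $I$ of $\wt Z$. If their difference has coefficients in $I^r$, the formal Poincar\'e lemma gives a homogeneous primitive with coefficients in $I^{r+1}$. The exponential of the corresponding invariant vector field makes the forms agree modulo $I^{r+1}$. These corrections converge. The last assertion is Lemma \ref{symbol}.
\end{proof}

We call this a \emph{chart along $Z$}. In a chart we take $\hbar=\partial_t^{-1}$, so that $[t,\hbar]=\hbar^2$.

\subsection{Regular and Fuchsian systems}

Until Definition \ref{fuchs}, modules may be algebraic or analytic. A coherent $\A$-module is \emph{holonomic} if it is supported on a Legendrian subvariety $\Lambda$. It is \emph{regular} if it locally has a lattice $L$ such that $L_1$ is killed by the reduced ideal of $\Lambda$. The same definition gives the regular holonomic $\E$-modules \cite[\S2]{KV}.

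Let $L$ be such a lattice. A function $h\in\OO(1)$ vanishing on $\wt\Lambda$, viewed as an element of $\A$, preserves $L$ and $\hbar L$. The induced operators $D_h$ on $L_1$ satisfy, for $a\in\OO(0)$,
$$[D_h,a]=H_h(a),\qquad D_{ah}=aD_h+\tfrac12H_h(a),\qquad [D_h,D_{h'}]=D_{\{h,h'\}}.$$
On the smooth part of $\wt\Lambda$ every invariant vector field is locally of the form $H_h$. Choose an invariant meromorphic volume form $\nu$ on $\wt\Lambda$. Then
$$\nabla_{H_h}=D_h-\tfrac12\operatorname{div}_\nu H_h$$
defines an integrable meromorphic connection on $\gamma^*L_1$, the \emph{symbol connection}. It is invariant under isomorphisms of symbol algebras. Changing $\nu$ adds a term $\frac12d\log a$, which does not affect regularity.

Where $H_h$ is minus the Euler field of $\wt\Lambda$, we put $\theta=D_h-\frac12$. This is a horizontal meromorphic endomorphism of $L_1$. Its eigenvalues are constant on each component of $\Lambda$ and are called the \emph{exponents} of $L$. Replacing $L$ by $\hbar L$ adds $1$ to them.

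Suppose that, in a chart, $\Lambda$ is conormal to $t=\phi(y,x)$. Write $\partial_1,\dots,\partial_n$ for the derivatives in $(y,x)$ and take $\nu=dy\,dx\,d\tau/\tau$. The symbol connection on the section $\tau=1$ and the endomorphism $\theta$ are then given by
\begin{equation}\label{fields}
v_i=\partial_i+(\partial_i\phi)\,\partial_t,\qquad \theta=(t-\phi)\,\partial_t .
\end{equation}

We call $L$ \emph{normalized} if moreover $L_1$ is pure and the exponents have real part in $[0,1)$. The following is a version of \cite[Theorem 5.1.6]{KK}.

\begin{prop}\label{normal}
A regular holonomic module $M$ has a unique normalized lattice. Morphisms preserve normalized lattices.
\end{prop}

\begin{proof}
Let $L,L'$ be normalized, and suppose that a morphism sends $L$ into $\hbar^{-c}L'$ with $c>0$. The induced map $L_1\to(\hbar^{-c}L')_1$ commutes with $\theta$. It therefore vanishes generically, and by purity everywhere. This proves functoriality and uniqueness, so existence is a local question.

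Put $M^\vee=\Ext^{n+1}_\A(M,\A)$. Then $M\simeq M^{\vee\vee}$; see \cite[\S2]{KV}, the algebraic case following by analytification. Let $K$ be a lattice of $M^\vee$ and put $L''=\Ext^{n+1}_{\A(0)}(K,\A(0))$. Since $\Ext^n_\OO(K_1,\OO)=0$, this is a lattice of $M$. Its reduction embeds in the pure sheaf $\Ext^{n+1}_\OO(K_1,\OO)$.

Choose a lattice $L'\subset L''$ whose reduction is killed by the ideal of $\Lambda$. This reduction is pure outside a nowhere dense subvariety of $\Lambda$. The sections of $L''$ which lie in $L'$ outside that subvariety form a lattice $L$. Purity of $L''_1$ implies that $L_1$ is pure, and so $L_1$ is killed by the ideal of $\Lambda$.

For an exponent $\lambda$, let $\pi_\lambda$ be the corresponding spectral projector of $\theta$. The sections of $L$ whose class in $L_1$ is killed by $\pi_\lambda$ form a lattice with the same two properties, in which $\lambda$ is replaced by $\lambda+1$. Starting from $\hbar^{-c}L$ with $c$ large, finitely many such steps give a normalized lattice.
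\end{proof}

\begin{defi}\label{fuchs}
An algebraic regular holonomic module is \emph{Fuchsian} if the symbol connection of its normalized lattice, on a smooth dense Zariski open subset of $\wt\Lambda$, is a regular algebraic connection.
\end{defi}

The last step of the preceding proof preserves the composition factors of the symbol connection. So any lattice whose reduction is pure and killed by the ideal of $\Lambda$ may be used in this definition. Fuchsian modules form a stack for the Zariski topology.

\section{Formal systems in generic position}

This section is analytic.

\subsection{Lattices attached to a polynomial}

Let $S$ be a complex manifold with coordinate vector fields $\partial_1,\dots,\partial_n$. Let $f\in\OO(S)[t]$ be monic and let $\delta\neq0$ be a multiple of its discriminant. By Hensel's lemma, $f$ has a unique root $\phi\equiv t \pmod f$ in the $f$-adic completion of $\OO_S[1/\delta][t]$. It satisfies $\partial_t\phi=0$. The formulas \eqref{fields} thus define commuting vector fields tangent to $f=0$.

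\begin{lemma}\label{nearby}
Let $N$ be a regular meromorphic connection on a neighbourhood of $\{f=0\}$, with poles along $f\delta=0$, and let $N_0$ be a Deligne lattice of $N$. Then
$$C_k=(N_0/f^kN_0)[1/\delta],$$
with the operators $v_i$, is a regular meromorphic connection on $S$.
\end{lemma}

\begin{proof}
Since $v_i(t-\phi)=0$, the connection $C_k$ is an iterated extension of copies of $C_1$. Take an embedded resolution of $f\delta=0$ which is an isomorphism outside $\delta=0$. Then $C_1$ is the direct image of the restriction of the Deligne lattice to the strict transform of $f=0$, with the connection defined by the equation $f/\partial_tf$. Apply (R1) and (R2).
\end{proof}

Now let $Y$ be a connected complex manifold with \'etale coordinates $y$, possibly a point. Let $S$ be a neighbourhood of $Y$ in $Y\times\C^m$, with coordinates $(y,x)$. Assume that $f\equiv t^d \pmod{x}$, and let $\delta$ be the discriminant itself.

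\begin{defi}
An \emph{$f$-lattice} is a coherent $\OO_Y[[x,\hbar]]$-module $L$ without $\hbar$-torsion, together with an integrable connection on $M=L[\hbar^{-1}]$, such that:
\begin{itemize}
\item[(i)] $L$ is stable under the $\hbar\partial_i$ and under $t=\hbar^2\partial_\hbar$;
\item[(ii)] $L_1$ is torsion-free over $\OO_Y[[x]]$;
\item[(iii)] $L_1$ is killed by $f$ and by the operators $(\partial_tf)\,\hbar\partial_i-\partial_if$.
\end{itemize}
\end{defi}

We record four consequences of the definition.

(a) The module $M$ is locally projective over $\OO_Y[[x,\hbar]][\hbar^{-1}]$. Indeed, its Fitting ideals are stable under the $\partial_i$, and a suitable derivative of any non-zero germ is a unit times a power of $\hbar$. We use the same argument for other modules with connection.

(b) We have $t^{dk}L\subset(x,\hbar)^kL$, so $\OO_Y[[x,t]]$ acts on each $\hbar^jL$. With $\partial_t=\hbar^{-1}$, the module $M$ has an integrable connection in the variables $(y,x,t)$. As $f\hbar^jL\subset\hbar^{j+1}L$, we have $M[1/f]=L[1/f]$.

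(c) By (iii), $L[1/\delta]$ is stable under the vector fields tangent to $f=0$. Hence
$$G_k=L_k[1/\delta]$$
carries the connection $(v_i)$ and the horizontal endomorphisms $\hbar$ and $\theta$. We call $L$ \emph{normalized} if the eigenvalues of $\theta$ on $G_1$ have real part in $[0,1)$.

(d) For $\alpha\in\C$ we may \emph{twist} $L$ by replacing $t$ with $t+\alpha\hbar$. This is conjugation by $\partial_t^\alpha$, so it fixes $\phi$ and the $v_i$ and replaces $\theta$ by $\theta+\alpha$.

\subsection{The local structure theorem}

For a closed polydisc $K\subset Y$ put $B=\OO_Y(K)$ and $R=B[[x,t]]$. Both are regular Noetherian domains. A hat denotes extension of scalars to $\OO_Y[[x,t]]$.

\begin{prop}\label{formaldeligne}
Let $\mathsf N$ be a finite $R[1/f]$-module with an integrable connection which is regular at the generic points of $f=0$. Over the interior of $K$, we have $\mathsf N\simeq\wh N$ for a regular meromorphic connection $N$ with poles along $f=0$.
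\end{prop}

\begin{proof}
Choose a projective modification $\pi$ of a neighbourhood of $K$ in $S\times\C$, an isomorphism outside $f=0$, such that $\pi^{-1}\{f=0\}$ has normal crossings and $Y'=\pi^{-1}(Y)$ is a union of its components. Pull $\mathsf N$ back to the corresponding scheme over $R$. By (R4) it has a logarithmic lattice which, on the completion at any closed point, is isomorphic to an Euler connection $d+\sum A_i\,d\log w_i$.

Such an isomorphism is defined on the formal completion along $Y'$ of a neighbourhood of the point. To see this, let $w_i=0$ be a component of $Y'$. Modulo $w_i^k$, the isomorphism is a formal horizontal map between logarithmic connections on $\{w_i=0\}$. It converges by (R3), and then by (R1) it does so on a polydisc independent of $k$.

The transition maps between these Euler models converge, again by (R3). So the models glue to a logarithmic connection on a neighbourhood of $Y'$. Let $N$ be its direct image with $f$ inverted. The theorem on formal functions, applied to $\pi$ and to its base change to $R$, gives $\wh N\simeq\mathsf N$.
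\end{proof}

\begin{thm}\label{local}
Let $L$ be a normalized $f$-lattice, and twist it by $\alpha$. For $\alpha$ outside a countable set, there are a regular meromorphic connection $N$ near $Y$ with poles along $f=0$, a Deligne lattice $N_0$, and a horizontal isomorphism $M[1/f]\simeq\wh N$ such that
$$M\subset\wh N,\qquad L\subset\wh N_0,\qquad L[1/\delta]=\wh N_0[1/\delta].$$
If $m=1$ and $\delta$ is a unit times a power of $x$, then $L=\wh N_0$.
\end{thm}

\begin{proof}
Cover $Y$ by the interiors of countably many polydiscs $K$. We first work over one of them and regard $L$ as a finite $B[[x,\hbar]]$-module. We assume that no twisted exponent is an integer.

\emph{Step 1: $f$ is injective on $M$.} The map $(\hbar^jL)_1\to(\hbar^{j+1}L)_1$ induced by $f$ is identified with $(\partial_tf)(\theta+j+1)$ acting on $L_1$. This is bijective on $G_1$, which contains $L_1$.

\emph{Step 2: $L$ is finite over $R$.} Put $\overline M=M/(x)M$ and let $\overline L$ be the image of $L$ in it. We claim:
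\begin{equation}\label{claim}
\text{$t$ is bijective on $\overline M$, with $\hbar$-adically continuous inverse.}
\end{equation}
Assume this. For large $a$ the module $\hbar^a(L/(x)L)$ maps isomorphically onto $\hbar^a\overline L$. Hence $\hbar^cL\subset(x,t)L$ for some $c$, and the same applies to each $\hbar^jL$. So the $(x,t)$-adic and $(x,\hbar)$-adic topologies of $L$ coincide, and $L$ is finite over $R$ by Nakayama's lemma for complete modules.

To prove \eqref{claim}, let $\kk$ be an algebraic closure of the fraction field of $B$, and extend scalars to $\kk[[x,\hbar]]$. Then $\overline M_\kk$ is a connection over $\kk((\hbar))$. By the Turrittin--Levelt theorem, \eqref{claim} holds for $\overline M_\kk$ once countably many $\alpha$ are excluded. Thus $L_\kk$ is finite over $\kk[[x,t]]$.

Since $L_\kk$ is stable under $f\partial_t$, the connection $L_\kk[1/f]$ is regular at the generic points of $f=0$. By (R4) its restriction to $x=0$ is regular. This restriction is $\overline M_\kk$, regarded over $\kk((t))$. Therefore the sum $L'_\kk=\sum_j(t\partial_t)^j\overline L_\kk$ is finite. It is a $\kk[[\hbar]]$-lattice stable under $\hbar\partial_\hbar=t\partial_t+1$. The eigenvalues of its residue lie in $\C$, by integrability in $y$. They are not integers, because $t$ is injective.

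Put $L'=\overline M\cap L'_\kk$. By (a), $\overline M$ is a direct summand of a free $B((\hbar))$-module, so $L'$ is finite over $B[[\hbar]]$. On $L'/\hbar L'$ the operator $\hbar\partial_\hbar$ is killed by a complex polynomial without integer roots. Hence it is bijective on every $\hbar^jL'$, and \eqref{claim} follows.

\emph{Step 3: identification of the lattice.} Proposition \ref{formaldeligne}, applied to $L[1/f]$, gives $N$. The modules $L[1/f]$ and $(L/fL)[1/\delta]$ carry connections, so they are projective over $R[1/f]$ and $(R/f)[1/\delta]$ respectively. With Step 1, this shows that $L[1/\delta]$ is a locally free logarithmic lattice.

Its residue is $\theta$ acting on $(L/fL)[1/\delta]$. Since $\theta\hbar=t-\phi$, the residue vanishes on the image of $\hbar L$. The quotient by this image is $G_1$. So the eigenvalues are $0$ and the twisted exponents, and no two of them differ by a non-zero integer. Choose a set $\Sigma$ of representatives of $\C/\Z$ containing them, and let $N_0$ be the corresponding Deligne lattice. Then $L[1/\delta]=\wh N_0[1/\delta]$.

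The torsion-free module $L$ and the reflexive module $\wh N_0$ agree outside $f=\delta=0$, which has codimension at least two. Hence $L\subset\wh N_0$. Under the last hypothesis of the theorem, this locus is contained in $x=t=0$. By (ii), $(\hbar,x)$ is a regular sequence on $L$, so $L/xL\subset\overline M$. By \eqref{claim}, $(x,t)$ is then a regular sequence on $L$. Therefore $L=\wh N_0$.

\emph{Step 4: gluing.} On the overlap of two polydiscs, the two connections have the same completion. This identification converges by (R3), so they glue along $Y$.
\end{proof}

In particular we obtain horizontal surjections
\begin{equation}\label{surj}
\wh C_k=(L/f^kL)[1/\delta]\longrightarrow G_k .
\end{equation}

\subsection{Convergence}

\begin{prop}\label{conv}
Let $M$ be a regular holonomic $\hE$-module on a complex contact manifold. Let $L$ be its normalized lattice and $p$ a point of its support $\Lambda$. The following hold near $p$.
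\begin{itemize}
\item[(i)] There is an integer $c$ with the following property. If $T\subset\Lambda$ is analytic of dimension at most $n-2$, and $s$ is a section of $L_{k+c}$ outside $T$, then the image of $s$ in $L_k$ extends across $T$.
\item[(ii)] The symbol connection is a regular meromorphic connection.
\item[(iii)] $M$ is the completion of a regular holonomic $\E$-module.
\end{itemize}
\end{prop}

\begin{proof}
By the generic position theorem \cite[Corollary 1.6.4]{KK}, we may assume that $p=dt$ at the origin of $S\times\C$, where $S$ is a ball in $\C^n$. We may also assume that $\Lambda$ is finite over $S$ and is the conormal variety of a Weierstrass polynomial $f$ (see \cite[\S2]{KV}). We regard $L$ as a coherent $\OO_S[[\hbar]]$-module. As in (a), $L[\hbar^{-1}]$ is projective. So there are a free module $F$ of finite rank and linear maps
$$\iota:L\to F,\qquad\kappa:F\to L,\qquad\kappa\iota=\hbar^c .$$

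(i) By Hartogs' theorem $\iota(s)$ extends. Hence $\hbar^cs$ extends to a section $s'$ of $L_{k+c}$. The image of $s'$ in $L_c$ vanishes by purity. So $s'=\hbar^cs''$, and $s''\in L_k$ is the required extension.

(ii) The completion $\mathsf L=\C[[x,\hbar]]\otimes L_p$ is a normalized $f$-lattice with $Y$ a point. Twisting is an automorphism of both $\E$ and $\hE$, so we may twist $M$ and apply Theorem \ref{local}. Take $S$ small enough that $\{\delta=0\}$ is topologically a cone in $S$.

By \eqref{surj} and Lemma \ref{nearby}, the completion at $0$ of the meromorphic connection $L_k[1/\delta]$ is a quotient of the completion of a regular one. So $L_k[1/\delta]$ is regular along each component of $\delta=0$, hence regular by (R1). The case $k=1$ is (ii).

(iii) The map \eqref{surj} converges near $0$ by (R3). By the cone structure and (R1), it extends to a morphism $C_k\to L_k[1/\delta]$ on all of $S$.

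Choose $a$ with $\delta^a\wh N_0\subset\mathsf L$, and let $s$ be a germ of $\delta^aN_0$. The coefficients of the powers of $\hbar$ in $\iota(s)$ are meromorphic on one ball, with poles along $\delta=0$. They have no pole at $0$, so they are holomorphic on that ball. Hence $\hbar^cs=\kappa\iota(s)$ lies in $L_p$.

Consequently the regular holonomic $\mathcal D$-module $N'=\mathcal D\,\delta^aN_0\subset N$ maps to $M_p$. Let $M'$ be the image of $\hE\otimes_{\mathcal D}N'\to M$. The completion of $M'\cap L$ contains $\delta^a\wh N_0$, hence $\delta^a\mathsf L$. So $M/M'$ is killed by $\delta^a$. It is also projective over $\OO_S[[\hbar]][\hbar^{-1}]$, so it is zero.

Thus $M$ is a quotient of the completion of a regular holonomic $\E$-module. Applying this to the kernel, we write $M$ as the cokernel of a morphism between two such completions. This morphism converges by the comparison theorem of Kashiwara--Kawai \cite[Chapter VI]{KK}, which states that
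$$\mathcal Hom_\E(M_1,M_2)\simeq\mathcal Hom_\E(M_1,\hE\otimes_\E M_2)$$
for regular holonomic $\E$-modules $M_1,M_2$.
\end{proof}

Part (iii) and the comparison theorem give the following.

\begin{cor}\label{formalconv}
On a complex contact manifold, completion is an equivalence from regular holonomic $\E$-modules to regular holonomic $\hE$-modules.
\end{cor}

\section{Algebraization}

In this section $V$ is affine and carries a symbol algebra $\A$, and $\Lambda\subset V$ is a closed Legendrian subvariety. We fix a regular holonomic $\A^\an$-module $M$ supported on $\Lambda$, with normalized lattice $L$.

\subsection{The smooth locus}

By Lemma \ref{chart} with $m=0$, there is an open set $U=\{g\ne0\}$ such that $\Lambda_0=\Lambda\cap U$ is smooth, is dense in $\Lambda$, and has a chart along it.

\begin{prop}\label{smooth}
\begin{itemize}
\item[(i)] On $U$, analytification is an equivalence from Fuchsian modules supported on $\Lambda_0$ to regular holonomic $\A^\an$-modules supported on $\Lambda_0$.
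\item[(ii)] Let $P$ be the algebraic lattice on $U$ with $P^\an=L|_U$, and put $\mathsf P_k=\Gamma(U,P_k)$. Then $L_k\subset L_k[1/g]=\mathsf P_k^\an$ on $V^\an$.
\end{itemize}
\end{prop}

\begin{proof}
(i) A lattice supported on $\Lambda_0$ is complete along $\Lambda_0$, so the chart acts on it. A normalized lattice thereby becomes a locally free $\OO_{\Lambda_0}[[\hbar]]$-module with an integrable connection, logarithmic along $\hbar=0$, with normalized exponents. Conversely, on such a module $\hbar\partial_i$ and $t$ raise the $\hbar$-adic order, so the completed algebra acts.

The lattice is therefore the same thing as the system of connections $L_k$ on $\Lambda_0$, with the horizontal maps $\hbar$, $\theta$ and $L_{k+1}\to L_k$. Each $L_k$ is an iterated extension of copies of $L_1$. In the algebraic case the Fuchsian condition thus says that all the $L_k$ are regular. Now apply (R1) and Proposition \ref{normal}.

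(ii) The inclusion follows from purity. On $L_k$ the chart acts through differential operators with coefficients regular on $U$. It therefore makes $L_k[1/g]$ a meromorphic connection on $\Lambda^\an$. This connection is regular by Proposition \ref{conv} (ii), and so is $\mathsf P_k^\an$. They agree on $\Lambda_0$, hence everywhere by (R1).
\end{proof}

We say that $L$ is \emph{algebraic} on a Zariski open set $W$ if each $L_k|_W$ is the analytification of a coherent submodule $Q_k$ of the sheaf on $W$ defined by $\mathsf P_k$. These submodules are unique, so the condition is local on $W$.

\subsection{Codimension one}

Let $Z$ be a component of $\Lambda\setminus U$. It has dimension $n-1$ and is isotropic. We shrink $V$ along $Z$ finitely many times, so we may assume that $Z=\Lambda\setminus U$ and that $Z$ is smooth.

\begin{lemma}\label{goodchart}
After shrinking, there is a chart along $Z$, with $m=1$, in which the completion of $\Lambda$ is finite over $\OO(Z)[[x]]$ and is conormal to $f=0$. Here $f\in\OO(Z)[x,t]$ is monic in $t$, $f\equiv t^d\pmod x$, and the discriminant of $f$ is $x^e$ times a unit of $\OO(Z)[[x]]$.
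\end{lemma}

\begin{proof}
Start with any chart and put $\zeta=\xi/\tau$. The contact form is $dt+\zeta\,dx+\sum(\eta_i/\tau)\,dy_i$. Over the generic point of $Z$, the completion of $\Lambda$ is a reduced formal curve. If $x$ and $\zeta$ both vanished on a branch, the vanishing of the contact form would give first $t=0$ and then $\eta=0$ on that branch, which is absurd.

Hence, after a contact transformation $(x,t)\mapsto(x+c\zeta,\,t-c\zeta^2/2)$ with $c\in\C$ general, $x$ vanishes on no branch. After shrinking, the completion of $\Lambda$ is finite over $\OO(Z)[[x]]$. The minimal polynomial $f_1$ of $t$ has all the required properties, except that it is a power series in $x$.

We make it a polynomial by Tougeron's finite determinacy argument. Let $f$ be the truncation of $f_1$ modulo $x^{2e+2}$, and write $f_1'=\partial_tf_1$. Since $x^{2e}\in(f_1,f_1'^2)$, the series $f$ is a unit times $f_1+x^2bf_1'^2$ for some $b$. Taylor's formula gives
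$$f_1(t+f_1'w)=f_1+f_1'^2\,\bigl(w+w^2r(w)\bigr)$$
with $r$ a polynomial in $w$. The equation $w+w^2r(w)=x^2b$ has a solution $w\in x^2\OO(Z)[[x,t]]$. Compose the chart with the contact transformation induced by $t\mapsto t+f_1'w$.
\end{proof}

Fix such a chart. Let $G_k^{\rm alg}$ be the extension of scalars of $\mathsf P_k$ to the completion of $V$ along $Z$. It is a finite $\OO(Z)((x))$-module with the connection $(v_i)$.

\begin{lemma}\label{tame}
After one further shrinking, $G_k^{\rm alg}\simeq R_k((x))$ for every $k$. Here $R_k$ is a regular algebraic connection on $Z$, on which $x\partial_x$ acts by a horizontal endomorphism.
\end{lemma}

\begin{proof}
Let $Z'$ be the reduced inverse image of $Z$ in the normalization of $\Lambda$. We may assume that the normalization is smooth, that $Z'$ is \'etale over $Z$, and that $Z'$ has an equation $u$. Restrict the symbol connection of $P$ to an algebraic section of $\gamma$. It is regular. By (R2) it has a logarithmic lattice along $Z'$, stable under $\theta$, whose restriction to $Z'$ is regular. Let $E$ be the completion of this lattice along $Z'$.

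The connection $(v_i)$ on $G_1^{\rm alg}=E[1/x]$ is computed from another section of $\gamma$ and another volume form. It differs from the preceding connection by terms $A\,d\log a$, with $A$ a horizontal endomorphism of $E$. On each component of $Z'$, these functions $a$, as well as $x$, are units times powers of $u$. Hence $E$ is stable under $\partial_y$ and $x\partial_x$. The connection on $u^jE/u^{j+1}E$ differs from the regular one above by terms $A\,d\log a_0$, with $A$ horizontal and $a_0$ a unit on $Z'$. So $E/xE$ is a regular connection on $Z$.

The connection $G_k^{\rm alg}$ is an iterated extension of copies of $G_1^{\rm alg}$. Split it as a module and rescale the copies of $E$ by suitable powers of $x$. This gives a lattice stable under $\partial_y$ and $x\partial_x$ whose reduction is regular.

On the quotient of this lattice by any power of $x$, the operator $x\partial_x$ is $\OO(Z)$-linear and horizontal, so it has constant eigenvalues. The lattice is therefore the product of its generalized eigenspaces, each of which is a regular connection on $Z$. Let $R_k$ be the sum of the generalized eigenspaces of $G_k^{\rm alg}$ whose eigenvalues have real part in $[0,1)$.
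\end{proof}

\begin{prop}\label{codimone}
The lattice $L$ is algebraic on a Zariski open set meeting $Z$.
\end{prop}

\begin{proof}
The completion $\wh L$ of $L$ along $Z$ is a normalized $f$-lattice over $Y=Z^\an$. By Proposition \ref{smooth} (ii), $\wh L_k[1/x]=R_k^\an((x))$. After a twist, which does not change this connection, Theorem \ref{local} gives a regular meromorphic connection $N$ near $Z^\an$ with $\wh N_0=\wh L$.

Let $\overline Z$ be a smooth projective compactification of $Z$ whose boundary has normal crossings. Let $\Delta$ be a small polydisc around a boundary point $b$, let $\rho$ be an equation of the boundary, and put $\Delta^*=\Delta\cap Z$. Substitute $x=\rho^ax'$. For large $a$, the coefficients of $f$ are holomorphic on $S'=\Delta\times\{|x'|<1\}$, and its discriminant vanishes only along $\rho x'=0$.

The local system of $N$ is defined on a set
$$\{y\in\Delta^*,\ |x|<\varepsilon(y),\ |t|<\varepsilon'(y),\ f\ne0\},$$
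where $\varepsilon,\varepsilon'$ are positive continuous functions. We take $\varepsilon$ so small that $|x'|<1$ on this set and all roots of $f$ satisfy $|t|<\varepsilon'(y)$. The local system extends to
$$\{y\in\Delta^*,\ |x'|<1,\ f\neq0\}.$$
Indeed, outside $x=0$ both sets are bundles of punctured discs or planes, and the inclusion is a homotopy equivalence on bases and on fibres. The resulting extension has trivial monodromy around the connected hypersurface $x=0$.

By (R1) and (R2), $N$ and $N_0$ therefore extend to a regular meromorphic connection on $S'\times\C$ with poles along $\rho f=0$, and to a Deligne lattice of it. By Lemma \ref{nearby},
$$C_k=(N_0/f^kN_0)[1/\rho x']$$
is a regular meromorphic connection on $S'$. The algebraic connection $R_k[x^{\pm1}]$ defines another one, say $G'_k$.

The horizontal surjection \eqref{surj} converges near $\Delta^*\times\{0\}$ by (R3). By parallel transport and (R1), it extends to a surjection $C_k\to G'_k$ on $S'$. The image of $N_0/f^kN_0$ is a coherent $\OO_{S'}$-submodule which generates $G_k'$, and its completion along $\Delta^*$ is $\wh L_k$.

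It follows that near $b$, for some $c$,
\begin{equation}\label{sandwich}
x^cR_k^\an[[x]]\subset\wh L_k\subset x^{-c}R_k^\an[[x]],
\end{equation}
and that $\wh L_k/x^cR_k^\an[[x]]$ is generated by finitely many sections meromorphic at $b$. Such inclusions also hold locally on $Z$. Since $\overline Z$ is compact, one $c$ works everywhere.

Extend the algebraic vector bundle $x^{-c}R_k[[x]]/x^cR_k[[x]]$ to a coherent sheaf on $\overline Z$. The analytic sections of this extension which lie in $\wh L_k/x^cR_k^\an[[x]]$ over $Z$ form a coherent subsheaf, because of the meromorphic generators. By GAGA this subsheaf is algebraic.

Finally, choose coherent algebraic submodules $Q'\subset Q''\subset\mathsf P_k$, both equal to $P_k$ on $U$, such that $\wh Q'\subset x^cR_k[[x]]$ and $\wh Q''\supset x^{-c}R_k[[x]]$. By \eqref{sandwich} and faithful flatness, $Q'^{\,\an}\subset L_k\subset Q''^{\,\an}$. The quotient $Q''/Q'$ is supported on $Z$, so it equals its completion. We have just shown that its analytic submodule $L_k/Q'^{\,\an}$ is algebraic. Hence so is $L_k$. No shrinking depended on $k$.
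\end{proof}

\subsection{Higher codimension}

\begin{thm}\label{alg}
The module $M$ is the analytification of a Fuchsian $\A$-module.
\end{thm}

\begin{proof}
By Proposition \ref{codimone}, $L$ is algebraic on $W=V\setminus T$, where $T\subset\Lambda$ is closed of dimension at most $n-2$. Let $I\subset\OO(V)$ be the ideal of $T$. Put
$$\Gamma_k=\Gamma(W,Q_k)\subset\mathsf P_k,\qquad F_k=\operatorname{im}(\Gamma_k\to\Gamma_1).$$
Since $Q_1$ is pure, $\Gamma_1$ is a finite $\OO(V)$-module by Grothendieck's finiteness theorem \cite[VIII]{SGA2}. Hence each $\Gamma_k$ is finitely generated. We shall show that the decreasing sequence $F_k$ is stationary.

\emph{Step 1: it is stationary at each point.} The module $\mathsf P_k/\Gamma_k$ has no non-zero element supported in $T$. By flatness, its analytification has no non-zero coherent submodule supported in $T$. Applying this to the image of $L_k$, we get $L_k\subset\Gamma_k^\an$.

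On the other hand, sections of $\Gamma_k^\an$ restrict to sections of $L_k$ outside $T$. By Proposition \ref{conv} (i), for each $p\in\Lambda$ there is an integer $c(p)$ such that
\begin{equation}\label{image}
\operatorname{im}(\Gamma_l^\an\to\Gamma_k^\an)_p=(L_k)_p\qquad\text{for } l\ge k+c(p).
\end{equation}
In particular $F_k/F_{k+1}$ vanishes at $p$ for all $k>c(p)$.

\emph{Step 2: it is stationary.} Put $\mathsf H=H^1(W,Q_1)=H^2_T(\Gamma_1)$. Let $J_k\subset\mathsf H$ be the image of $\Gamma_k$ under the connecting map of
$$0\to Q_1\xrightarrow{\ \hbar^k\ }Q_{k+1}\to Q_k\to0 .$$
The $J_k$ form an increasing sequence of finite $\OO(V)$-modules, and
\begin{equation}\label{quot}
J_k/J_{k-1}\simeq\Gamma_k/(\operatorname{im}\Gamma_{k+1}+\hbar\Gamma_{k-1})\simeq F_k/F_{k+1}.
\end{equation}
Let $J$ be their union.

We now use an argument of Brodmann and Lashgari Faghani \cite{BL}. Since $H^0_T(\Gamma_1)=H^1_T(\Gamma_1)=0$, the module
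$$\Hom(\OO(V)/I,\mathsf H)\simeq\operatorname{Ext}^2(\OO(V)/I,\Gamma_1)$$
is finite. As $J_k$ is finite, $\Hom(\OO(V)/I,J/J_k)$ is finite too. Every element of $J/J_k$ is killed by a power of $I$. So $J/J_k$ has the same support as this finite module, and that support is closed.

These supports decrease with $k$, and by Step 1 no closed point lies in all of them. Hence $J=J_c$ for some $c$. Thus $F_k$ is stationary. Its limit $F$ satisfies $F^\an=L_1$ by \eqref{image}.

\emph{Step 3: the algebraic lattice.} By \eqref{quot}, $\Gamma_k=\operatorname{im}\Gamma_{k+1}+\hbar\Gamma_{k-1}$ for $k>c$. Iterating gives $\Gamma_k=\operatorname{im}\Gamma_{k+1}+\hbar^{k-c}\Gamma_c$. By successive corrections, $\Gamma=\varprojlim\Gamma_k$ maps onto $F$.

The module $\Gamma$ is complete, has no $\hbar$-torsion, and has finite reduction $F$. So it defines a coherent $\A(0)$-module $\overline Q$. By \eqref{image} we have compatible inclusions $\overline Q_k^{\,\an}\subset L_k$. The inclusion is an equality for $k=1$, hence for all $k$. Thus $\overline Q^{\,\an}\simeq L$. The module $\A\otimes_{\A(0)}\overline Q$ is Fuchsian because $\overline Q|_U=P$.
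\end{proof}

\section{Algebraic microlocal Riemann--Hilbert correspondence}

\subsection{The equivalence}

A subscript $\Lambda$ denotes objects supported on $\Lambda$. Recall from \cite[Theorem 1.1]{CKNS2} that on a complex contact manifold the stack $\HR(\E)$ of regular holonomic modules is equivalent to the stack $\mP$ of microlocal perverse sheaves. On $P^*X$ this is the theorem of \cite{W}. Both stacks are self-dual, so we ignore variance.

\begin{thm}\label{main}
Let $V$ be a smooth complex algebraic contact variety and $\Lambda\subset V$ a closed Legendrian subvariety. Analytification, completion and the Riemann--Hilbert functor are equivalences
$$\Fuchs_\Lambda(\hE_V)\xrightarrow{\ \sim\ }\HR_\Lambda(\hE_{V^\an})\xleftarrow{\ \sim\ }\HR_\Lambda(\E_{V^\an})\simeq\mP_\Lambda(V^\an).$$
Hence the Zariski stack of Fuchsian $\hE_V$-modules is equivalent to the stack of microlocal perverse sheaves with algebraic support.
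\end{thm}

\begin{proof}
The middle functor is an equivalence by Corollary \ref{formalconv}. The first is a functor of Zariski stacks, so we may place ourselves in the situation of Section 4. It is essentially surjective by Theorem \ref{alg}, and it is faithful. It remains to show that it is full.

Let $Q,Q'$ be the normalized lattices of two Fuchsian modules, and let $\psi$ be a morphism between the analytifications. It sends $Q^\an$ into $Q'^{\,\an}$ by Proposition \ref{normal}. It is algebraic on $U$ by Proposition \ref{smooth} (i).

For $s\in\Gamma(V,Q_k)$, the section $\psi(s)$ therefore belongs to $\Gamma(U,Q'_k)$. Its class in $\Gamma(U,Q'_k)/\Gamma(V,Q'_k)$ vanishes after analytification. By faithful flatness, $\psi(s)\in\Gamma(V,Q'_k)$. Passing to the limit over $k$ shows that $\psi$ is algebraic.
\end{proof}

\subsection{Consequences}

The proof is local. On $P^*X$ it therefore applies to the ring $\hE_X$ of algebraic formal microdifferential operators, and gives the following refinement of the correspondence of \cite{W}.

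\begin{cor}
Let $X$ be a smooth algebraic variety, $\Omega\subset P^*X$ a Zariski open set, and $\mathcal F$ a microlocal perverse sheaf on $\Omega^\an$ with algebraic support. There is a Fuchsian $\hE_X|_\Omega$-module $M$ with an isomorphism
$$M^\an\simeq\hE_{X^\an}\otimes_{\E_{X^\an}}\mu\!\operatorname{RH}(\mathcal F),$$
and this pair is unique up to unique isomorphism.
\end{cor}

The Fuchsian condition is purely algebraic, so it is preserved by automorphisms of the ground field. This gives a statement about microlocal perverse sheaves alone.

\begin{cor}
For every field automorphism $\sigma$ of $\C$ there is a $\sigma$-linear equivalence
$$\mP_\Lambda(V^\an)\simeq\mP_{\Lambda^\sigma}\bigl((V^\sigma)^\an\bigr).$$
\end{cor}

\begin{remark}
By Proposition \ref{conv} (ii), the Fuchsian condition only concerns the behaviour of a regular holonomic module at infinity on $\Lambda$. It holds automatically when $\Lambda$ is complete. In general it cannot be dropped. On $P^*\C^2$, consider the systems
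$$tu=0,\qquad(\partial_y-h(y))u=0\qquad(h\in\C[y]).$$
They are regular holonomic and pairwise non-isomorphic, yet they all have the same analytification. Only the system with $h=0$ is Fuchsian.
\end{remark}

\appendix
\section{Regular connections}

All connections are integrable.

\medskip\noindent\textbf{(R1)} \cite[II, \S\S4--5]{D}. Let $D$ be a hypersurface with smooth complement in a reduced complex space. Regular meromorphic connections with poles along $D$ are equivalent to local systems on the complement. On a smooth algebraic variety, regular algebraic connections are equivalent to local systems. Regularity is stable under subquotients, extensions, internal Hom, inverse images and finite direct images, and is unaffected by enlarging $D$. On a manifold it can be tested at general points of $D$.

\medskip\noindent\textbf{(R2)} \cite[II, \S5]{D}. Fix a set $\Sigma$ of representatives of $\C/\Z$. If $D$ has normal crossings, a regular connection has a unique locally free logarithmic lattice whose residues have eigenvalues in $\Sigma$. This lattice is functorial. Its restriction to a component of $D$, with the connection defined by a meromorphic equation of that component, is regular.

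For an arbitrary hypersurface in a manifold, the \emph{Deligne lattice} is the reflexive hull of the direct image of this lattice from a resolution. Adding $A\,d\log a$ to a connection, with $A$ a horizontal endomorphism and $a$ a non-zero meromorphic function, preserves regularity.

\medskip\noindent\textbf{(R3)} \cite[Chapter VI]{KK}. Let $N$ be a regular meromorphic connection on a manifold and let $p$ be a point. Every horizontal element of $\wh\OO_p\otimes N_p$ belongs to $N_p$.

\medskip\noindent\textbf{(R4)} Let $\kk$ be algebraically closed of characteristic zero. Let $\mathsf N$ be a finite $\kk[[z_1,\dots,z_r]][1/f]$-module with a connection which is regular at the generic points of $f=0$. On any smooth modification on which $f=0$ has normal crossings, $\mathsf N$ is regular along every component of $f=0$. For $r=2$ this is due to Andr\'e \cite[\S6.1]{A}. In general it follows from Kedlaya's theorem that the irregularity b-divisor is nef, and hence bounded above by its trace \cite[Theorem 3.2.1 and Lemma 1.4.10]{Ke3}.

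On the completion at any closed point of the modification, $\mathsf N$ then has a basis in which the connection is $d+\sum A_i\,d\log w_i$. Here the $A_i$ are commuting constant matrices, whose eigenvalues may be taken in a prescribed set of representatives of $\kk/\Z$; see \cite{GL} and \cite[\S4.1]{Ke1}. In particular, the restriction of $\mathsf N$ to a formal arc not contained in $f=0$ is regular.

\begin{thebibliography}{CKNS2}
\bibitem[A]{A} Y. Andr\'e, \emph{Structure des connexions m\'eromorphes formelles de plusieurs variables et semi-continuit\'e de l'irr\'egularit\'e}, Invent. Math. 170 (2007).
\bibitem[An]{An} E. Andronikof, \emph{A microlocal version of the Riemann--Hilbert correspondence}, Topol. Methods Nonlinear Anal. 4 (1994).
\bibitem[Bj]{Bj} J.-E. Bj\"ork, \emph{Analytic $\mathcal D$-modules and applications}, Kluwer, 1993.
\bibitem[BPW]{BPW} T. Braden, N. Proudfoot, B. Webster, \emph{Quantizations of conical symplectic resolutions I}, Ast\'erisque 384 (2016).
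\bibitem[BL]{BL} M. Brodmann, A. Lashgari Faghani, \emph{A finiteness result for associated primes of local cohomology modules}, Proc. Amer. Math. Soc. 128 (2000).
\bibitem[Ch]{Ch} H.-Y. Chen, \emph{GAGA for DQ-algebroids}, Rend. Semin. Mat. Univ. Padova 123 (2010).
\bibitem[CKNS1]{CKNS1} L. C\^ot\'e, C. Kuo, D. Nadler, V. Shende, \emph{Perverse microsheaves}, arXiv:2209.12998.
\bibitem[CKNS2]{CKNS2} L. C\^ot\'e, C. Kuo, D. Nadler, V. Shende, \emph{The microlocal Riemann--Hilbert correspondence for complex contact manifolds}, arXiv:2406.16222.
\bibitem[D]{D} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970, with erratum.
\bibitem[F]{F} B. Fedosov, \emph{A simple geometrical construction of deformation quantization}, J. Differential Geom. 40 (1994).
\bibitem[GL]{GL} R. G\'erard, A. H. M. Levelt, \emph{Sur les connexions \`a singularit\'es r\'eguli\`eres dans le cas de plusieurs variables}, Funkcial. Ekvac. 19 (1976).
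\bibitem[G]{G} V. Ginsburg, \emph{Characteristic varieties and vanishing cycles}, Invent. Math. 84 (1986).
\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi, T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.
\bibitem[K]{K} M. Kashiwara, \emph{Quantization of contact manifolds}, Publ. RIMS 32 (1996).
\bibitem[KK]{KK} M. Kashiwara, T. Kawai, \emph{On holonomic systems of microdifferential equations III}, Publ. RIMS 17 (1981), 813--979.
\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Deformation quantization modules}, Ast\'erisque 345 (2012).
\bibitem[KV]{KV} M. Kashiwara, K. Vilonen, \emph{Microdifferential systems and the codimension-three conjecture}, Ann. of Math. 180 (2014), 573--620.
\bibitem[Ke1]{Ke1} K. Kedlaya, \emph{Good formal structures for flat meromorphic connections, I: Surfaces}, Duke Math. J. 154 (2010).
\bibitem[Ke3]{Ke3} K. Kedlaya, \emph{Good formal structures for flat meromorphic connections, III: Irregularity and turning loci}, Publ. RIMS 57 (2021); arXiv:1308.5259.
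\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.
\bibitem[W]{W} I. Waschkies, \emph{Microlocal perverse sheaves}, arXiv:math/0209341. See also \emph{The stack of microlocal perverse sheaves}, Bull. Soc. Math. France 132 (2004), and \emph{Microlocal Riemann--Hilbert correspondence}, Publ. RIMS 41 (2005).
\end{thebibliography}

\end{document}
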